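\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{esint}
\usepackage{mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}

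\title[Alexandrov's theorem on RCD spaces]{Alexandrov's theorem on non-collapsed spaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a semiconcave function on a non-collapsed $\RCD(K,n)$ space has a pointwise second-order Taylor expansion almost everywhere. This extends Perelman's theorem from lower sectional curvature bounds to lower Ricci curvature bounds. The proof combines a global measure estimate for contact sets with an almost splitting estimate that is linear in the error. On general $\RCD(K,N)$ spaces we obtain expansions in the mean for supersolutions, and we show by an example that these need not be pointwise, even for distance functions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-introduction}
A classical theorem of Alexandrov~\cite{Ale39} states that a convex function on $\R^n$ has a second-order Taylor expansion at almost every point. It allows one to compute pointwise with non-smooth objects in convex geometry, in optimal transport and in the theory of viscosity solutions. Calder\'on--Zygmund~\cite{CZ61} showed that subharmonic functions have such expansions in an integral sense, and Bangert~\cite{Ban79} proved Alexandrov's theorem on Riemannian manifolds.

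On a singular space, the theorem becomes a statement about the second-order structure of the space itself. Perelman~\cite{Per94} proved it on finite-dimensional Alexandrov spaces, that is, under a synthetic lower bound on the sectional curvature; a detailed treatment was given by Ambrosio--Bertrand~\cite{AB18}. Their charts are built from distance functions, and the argument depends on the semiconcavity of these functions. This property is lost when only the \emph{Ricci} curvature is bounded below.

In this paper we prove Alexandrov's theorem on \emph{non-collapsed} $\RCD(K,n)$ spaces, namely those whose reference measure is $\mathcal{H}^n$; see \cite{DPG18}. This class contains the $n$-dimensional Alexandrov spaces and the non-collapsed limits of $n$-manifolds with a uniform lower Ricci bound. To our knowledge, the result is new already for such limits.

We recall what is known about second derivatives on $\RCD$ spaces. Gigli~\cite{Gig18} constructed the Hessian as an $L^2$ tensor for functions with square integrable Laplacian, and Brena--Gigli~\cite{BG} studied the Hessian of a convex function as a measure. Bru\`e--Mondino--Semola~\cite{BMS23} corrected harmonic coordinates by quadratic polynomials in order to expand the volume of small balls at almost every point. These results are of an integral nature, whereas a Taylor expansion at $x$ must control the function at \emph{every} point near $x$, including singular points, which may be dense.

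\subsection{Main result}
Let $(X,d,\m)$ be an $\RCD(K,N)$ space with $N<\infty$, and let $n$ be its essential dimension~\cite{BS20}. A \emph{harmonic chart} is a locally Lipschitz map $\phi:U\to\R^n$ with harmonic components, where $U\subset X$ is open. We set
\begin{equation*}
U_\phi\coloneqq\{x\in U:\det(\langle\nabla\phi_i,\nabla\phi_j\rangle)(x)>0\}.
\end{equation*}
Countably many of these sets cover $X$ up to a null set; see \cite{BPS21}. A locally Lipschitz function $u$ is \emph{$\lambda$-concave} in an open set if $t\mapsto u(\gamma_t)-\lambda t^2/2$ is concave for every unit speed minimizing geodesic $\gamma$ in that set. It is \emph{semiconcave} if each point has a neighborhood in which it is $\lambda$-concave for some $\lambda\geq0$.

\begin{theorem}[Alexandrov's theorem]\label{thm-main}
Let $(X,d,\mathcal{H}^n)$ be an $\RCD(K,n)$ space, let $\phi:U\to\R^n$ be a harmonic chart, and let $u$ be semiconcave in $U$. Then for almost every $x\in U_\phi$ there is a polynomial $P$ on $\R^n$ of degree at most two such that
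\begin{equation*}
u(y)=P(\phi(y))+o\big(d(x,y)^2\big)\quad\text{as }y\to x.
\end{equation*}
\end{theorem}

By linearity, the conclusion also holds for locally Lipschitz convex functions and for their differences. The space may be non-compact and may have boundary.

\subsection{Supersolutions}
The first half of the proof uses only an upper bound on the Laplacian, and it does not require non-collapsing.

\begin{theorem}[Expansion in the mean]\label{thm-mean}
Let $(X,d,\m)$ be an $\RCD(K,N)$ space, let $\phi:U\to\R^n$ be a harmonic chart, and let $u$ be locally Lipschitz in $U$ with $\Delta u$ locally bounded above. Then for almost every $x\in U_\phi$ there is a polynomial $P$ of degree at most two such that
\begin{equation*}
\fint_{B_r(x)}|u-P(\phi)|\dm+\sup_{B_r(x)}\big(P(\phi)-u\big)^+=o(r^2)\quad\text{as }r\to0.
\end{equation*}
\end{theorem}

In particular, this applies to squared distance functions. We touch $u$ from below by an envelope whose Laplacian is of size at most $a$, and show that the contact set misses a set of measure $O(1/a)$. As in Mooney's proof~\cite{Moo19} of the $W^{2,\varepsilon}$ estimate of Lin~\cite{Lin86}, the contact set is estimated globally, with no covering argument. Here the envelope solves an obstacle problem, and so no charts are needed to construct it.

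\subsection{A linear almost splitting estimate}
The main difficulty is the pointwise upper bound for $u-P(\phi)$. In $\R^n$ it follows from Theorem~\ref{thm-mean}, because subtracting an affine function preserves concavity. In our setting the Hessian of $\phi$ is only square integrable, and this gives too little control of $\phi$ along the geodesics issuing from a given point $y$. We use the following estimate instead. We write $d_y=d(\cdot,y)$ and $|\nabla\Psi|^2=\sum_i|\nabla\Psi_i|^2$.

\begin{theorem}\label{thm-linear}
Let $(X,d,\m)$ be an $\RCD(-\delta,n)$ space, where $\delta>0$ and $n$ is an integer. Let $\Psi:B_8(y)\to\R^n$ be a $1$-Lipschitz map with bounded Laplacian such that $\Psi(y)=0$ and
\begin{equation*}
\fint_{B_8(y)}\big(n-|\nabla\Psi|^2+|\Delta\Psi|\big)\dm\leq\delta.
\end{equation*}
Then
\begin{equation*}
\fint_{B_1(y)}\big(d_y^2-|\Psi|^2\big)\dm\leq C(n)\delta.
\end{equation*}
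\end{theorem}

A bound that merely tends to zero with $\delta$ belongs to the almost splitting theory of Cheeger--Colding~\cite{CC96}. The point of Theorem~\ref{thm-linear} is that the rate is linear, with no further assumption on the center $y$. We apply it at scale $r$ with $\delta=o(r)$, and any power of $\delta$ less than one would be insufficient. The map $\Psi(x)=(1-\delta/(2n))x$ on $\R^n$ shows that the rate is optimal.

\subsection{Failure of pointwise expansions}
For each $N>5$, we construct an $\RCD(0,N)$ structure on $\R^5$ such that the identity is a harmonic chart, while no distance function has a pointwise second-order expansion at a typical point of the unit cube. Thus the average in Theorem~\ref{thm-mean} cannot be replaced by a supremum, even for distance functions. The construction also shows that Theorem~\ref{thm-linear} fails if the dimension bound exceeds the number of components of $\Psi$.

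Two questions are not settled here. We do not know whether Theorem~\ref{thm-main} holds on collapsed spaces, or whether its conclusion holds on non-collapsed spaces for distance functions, which need not be semiconcave.

\subsection{Organization of the paper}
Section~\ref{sec-preliminaries} collects the calculus that we use and contains the measure estimate. Theorems~\ref{thm-mean} and~\ref{thm-linear} are proved in Sections~\ref{sec-mean} and~\ref{sec-linear}. In Section~\ref{sec-main} we combine them to prove Theorem~\ref{thm-main}. The example is given in Section~\ref{sec-counterexample}.

\section{Preliminaries}\label{sec-preliminaries}
Throughout, $(X,d,\m)$ is an $\RCD(K,N)$ space with full support, $N<\infty$ and, without loss of generality, $K\leq0$. The inequality $\Delta u\leq f$ in $U$ means that
\begin{equation*}
-\int\langle\nabla u,\nabla\zeta\rangle\dm\leq\int f\zeta\dm
\end{equation*}
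for every Lipschitz $\zeta\geq0$ with compact support in $U$. We denote by $\mathcal{D}(U)$ the algebra of locally Lipschitz functions in $U$ with locally bounded Laplacian. We use the following standard facts.

\begin{enumerate}[(a)]
\item The space is proper and geodesic. It satisfies the Bishop--Gromov inequality and a local $(1,1)$-Poincar\'e inequality~\cite{Raj12}. If $f$ is locally Lipschitz, then its slope $\lip f$ and its ascending slope both equal $|\nabla f|$ a.e.~\cite{Che99,AGS14a}. If moreover $|\nabla f|\leq L$ a.e. in $B_{3r}(x)$, then $f$ is $L$-Lipschitz in $B_r(x)$~\cite{AGS14b}.

\item For every $y\in X$ we have $|\nabla d_y|=1$ a.e., and the Laplacian comparison theorem~\cite{Gig15} gives
\begin{equation}\label{eq-comparison}
\Delta d_y^2\leq2N+|K|d_y^2.
\end{equation}

\item The resolvent $R=(1-\Delta)^{-1}$ preserves positivity and integrals, and $\|Rg\|_\infty+\Lip(Rg)\leq C\|g\|_\infty$~\cite{AGS14b}. For every compact subset of an open set $U$, there is $\chi\in\mathcal{D}(X)$ with compact support in $U$ such that $0\leq\chi\leq1$ and $\chi=1$ on that subset~\cite{AMS16}.

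\item Every $f\in\mathcal{D}(U)$ has a symmetric Hessian in $L^2_{\mathrm{loc}}$, which obeys the usual product rule. If $f,g\in\mathcal{D}(U)$, then $\langle\nabla f,\nabla g\rangle$ and $|\nabla f|$ belong to $W^{1,2}_{\mathrm{loc}}(U)$, with
\begin{equation}\label{eq-hessian-rule}
\big|\nabla\langle\nabla f,\nabla g\rangle\big|\leq|\Hess f||\nabla g|+|\Hess g||\nabla f|,\qquad\big|\nabla|\nabla f|\big|\leq|\Hess f|.
\end{equation}
If $f$ is harmonic, then $\Delta|\nabla f|^2\geq2K|\nabla f|^2$. See \cite{Sav14,Gig18}, and \cite{AMS16} for the localization.

\item The tangent module has dimension $n$~\cite{GP22,BS20}. Hence $\nabla\phi_1,\dots,\nabla\phi_n$ form a basis on $U_\phi$ for each harmonic chart $\phi$.

\item If $X$ is non-collapsed, then $\Delta f=\tr\Hess f$ for $f\in\mathcal{D}(U)$~\cite{Han18}, and $\m(B_r(x))\leq C(K,n)r^n$ for $r\leq1$~\cite{DPG18}. Moreover, almost every point has a neighborhood homeomorphic to an open subset of $\R^n$~\cite{KM21}.
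\end{enumerate}

Summing the Poincar\'e inequality over dyadic radii shows that, for $f\in W^{1,2}_{\mathrm{loc}}$ and $k\geq0$,
\begin{equation}\label{eq-telescope}
\fint_{B_r(x)}|f|\dm=o(1)\ \text{ and }\ \fint_{B_r(x)}|\nabla f|\dm=o(r^k)\quad\Longrightarrow\quad\fint_{B_r(x)}|f|\dm=o(r^{k+1}).
\end{equation}
We also need the usual mean value inequalities.

\begin{lemma}\label{lem-mean-value}
Let $r\leq4$, $\Lambda\geq0$ and $v\in W^{1,2}(B_{2r}(x))$. The following hold with $C=C(K,N)$.
\begin{enumerate}[(i)]
\item If $\Delta v\geq-\Lambda$, then $\displaystyle\esssup_{B_r(x)}v\leq C\fint_{B_{2r}(x)}|v|\dm+C\Lambda r^2$.
\item If $v\geq0$ and $\Delta v\leq v+\Lambda$, then $\displaystyle\fint_{B_r(x)}v\dm\leq C\essinf_{B_r(x)}v+C\Lambda r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both follow from the parabolic theory under doubling and Poincar\'e inequalities~\cite{Stu95,Stu96}. For (i), apply the $L^1$--$L^\infty$ estimate to the subsolution $(v-\Lambda t)^+$ of the heat equation. For (ii), the supersolution $e^t(v+\Lambda t)$ lies above the Dirichlet heat flow of $v$ in $B_{2r}(x)$, whose kernel at time $r^2$ is at least $c/\m(B_r(x))$ on $B_r(x)\times B_r(x)$.
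\end{proof}

The next lemma is the familiar first variation formula along curves of steepest ascent; compare \cite{Gig15}.

\begin{lemma}\label{lem-first-variation}
Let $f$ and $g$ be locally Lipschitz. Then almost every $z$ has the following property. If $\ell=|\nabla f|(z)$ and $c$ is a curve with
\begin{equation*}
d(c_t,z)\leq\ell t+o(t)\quad\text{and}\quad f(c_t)-f(z)=\ell^2t+o(t)\quad\text{as }t\to0^+,
\end{equation*}
then $g(c_t)-g(z)=t\langle\nabla f,\nabla g\rangle(z)+o(t)$.
\end{lemma}

\begin{proof}
For almost every $z$ and all rational $\varepsilon$, we have
\begin{equation*}
\lip(f+\varepsilon g)(z)^2=\ell^2+2\varepsilon\langle\nabla f,\nabla g\rangle(z)+\varepsilon^2|\nabla g|^2(z).
\end{equation*}
If $p$ is a limit point of $(g(c_t)-g(z))/t$, then
\begin{equation*}
\ell^2+\varepsilon p\leq\ell\,\lip(f+\varepsilon g)(z)\leq\ell^2+\varepsilon\langle\nabla f,\nabla g\rangle(z)+\tfrac12\varepsilon^2|\nabla g|^2(z).
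\end{equation*}
We let $\varepsilon\to0$ from both sides.
\end{proof}

We end this section with the measure estimate. Its proof is the classical penalization of the obstacle problem. The use of obstacle problems to produce functions with bounded Laplacian on $\RCD$ spaces is due to Gigli--Mosconi~\cite{GM15}.

\begin{lemma}[Measure estimate]\label{lem-measure}
Let $v$ be Lipschitz with compact support, and suppose that $\Delta v\leq v+f$ in $X$, where $0\leq f\in L^1\cap L^\infty$. For every $a>0$ there is $\eta\in\mathcal{D}(X)$ such that $\eta\leq v$, $-f\leq\eta-\Delta\eta\leq a$, and
\begin{equation*}
\m(\{\eta<v\})\leq\frac1a\int(v+f)\dm.
\end{equation*}
\end{lemma}

\begin{proof}
The function $\bar v=v+Rf$ satisfies $\bar v-\Delta\bar v\geq0$. Let $\beta_\varepsilon(s)=\min\{s^+/\varepsilon,1\}$. Minimizing the associated strictly convex functional on $W^{1,2}(X)$, we find a solution of
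\begin{equation*}
\eta_\varepsilon-\Delta\eta_\varepsilon=g_\varepsilon\coloneqq a\beta_\varepsilon(\bar v-\eta_\varepsilon).
\end{equation*}
Testing with $(\eta_\varepsilon-\bar v)^+$ gives $\eta_\varepsilon\leq\bar v$. Since $\eta_\varepsilon=Rg_\varepsilon$ and $0\leq g_\varepsilon\leq a$, the functions $\eta_\varepsilon$ are uniformly bounded and uniformly Lipschitz, and
\begin{equation*}
\int g_\varepsilon\dm=\int\eta_\varepsilon\dm\leq\int\bar v\dm=\int(v+f)\dm.
\end{equation*}
Along a sequence $\varepsilon\to0$, we have $g_\varepsilon\rightharpoonup g$ in $L^2$ with $0\leq g\leq a$, and $\eta_\varepsilon\to Rg\leq\bar v$ locally uniformly. At each point where $Rg<\bar v$, eventually $g_\varepsilon=a$. By Fatou's lemma, $\eta=Rg-Rf$ has the required properties.
\end{proof}

\section{Expansions of supersolutions}\label{sec-mean}
In this section we prove Theorem~\ref{thm-mean}. We fix a harmonic chart $\phi:U\to\R^n$ and begin with functions whose Laplacian is bounded on both sides.

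\begin{lemma}\label{lem-bounded}
Let $\eta\in\mathcal{D}(U)$. For almost every $x\in U_\phi$ there is a polynomial $P$ of degree at most two such that $v=\eta-P(\phi)$ satisfies
\begin{equation}\label{eq-v}
\sup_{B_r(x)}|v|=o(r^2)\quad\text{and}\quad\fint_{B_r(x)}|\nabla v|\dm=o(r).
\end{equation}
\end{lemma}

\begin{proof}
By (e), there are measurable functions $b_i$ and $A_{ij}=A_{ji}$ such that
\begin{equation}\label{eq-coefficients}
\nabla\eta-\sum_ib_i\nabla\phi_i=0\quad\text{and}\quad\Hess\eta-\sum_ib_i\Hess\phi_i-\sum_{i,j}A_{ij}\,\dd\phi_i\otimes\dd\phi_j=0
\end{equation}
a.e. in $U_\phi$. Consider the pairwise inner products of the vector fields $\nabla\eta,\nabla\phi_i$, and those of the tensors $\Hess\eta$, $\Hess\phi_i$, $\dd\phi_i\otimes\dd\phi_j$. These are finitely many locally integrable functions. Let $x$ be a Lebesgue point of all of them at which \eqref{eq-coefficients} holds.

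We freeze the coefficients $b=b(x)$ and $A=A(x)$. The squared norms of the two expressions in \eqref{eq-coefficients} then become linear combinations of these inner products with constant coefficients, and they vanish at $x$. Hence their averages over $B_r(x)$ tend to zero. Set
\begin{equation*}
P(\xi)=\eta(x)+b\cdot(\xi-\phi(x))+\tfrac12A(\xi-\phi(x))\cdot(\xi-\phi(x)).
\end{equation*}
In $B_r(x)$, the fields $\nabla v$ and $\Hess v$ differ from the two frozen expressions by at most $Cr$ and $Cr\sum_i|\Hess\phi_i|$, respectively. Therefore
\begin{equation*}
\fint_{B_r(x)}\big(|\nabla v|^2+|\Hess v|^2\big)\dm\to0.
\end{equation*}
Using \eqref{eq-hessian-rule}, we apply \eqref{eq-telescope} first to $|\nabla v|$ and then to $v$. This gives the second estimate in \eqref{eq-v}, and also $\fint_{B_r(x)}|v|\dm=o(r^2)$.

Finally, $\Delta v$ is bounded near $x$. For $\theta\in(0,1)$ and $y\in B_r(x)$, Lemma~\ref{lem-mean-value}(i), applied to $\pm v$ in $B_{2\theta r}(y)$, yields
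\begin{equation*}
|v(y)|\leq C_\theta\fint_{B_{3r}(x)}|v|\dm+C\theta^2r^2.
\end{equation*}
We divide by $r^2$, let $r\to0$, and then let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mean}]
Let $B\Subset U$ be a ball, and let $\chi$ be a cut-off function as in (c) with $\chi=1$ on $B$. By the product rule, $\chi u$ satisfies the assumptions of Lemma~\ref{lem-measure}, with $f$ a multiple of the indicator function of the support of $\chi$. We apply that lemma with $a=1,2,\dots$, and then apply Lemma~\ref{lem-bounded} to each envelope. It follows that for almost every $x\in B\cap U_\phi$ there is $\eta\in\mathcal{D}(X)$ such that $w=u-\eta$ is nonnegative in $B$, the point $x$ belongs to $\{w=0\}$ and is a density point of it, and \eqref{eq-v} holds at $x$.

Fix $\theta\in(0,1)$. By density and doubling, if $r$ is small, then every ball $B_{\theta r}(y)$ with $y\in B_r(x)$ meets $\{w=0\}$. Since $w$ is continuous and $\Delta w\leq C$, Lemma~\ref{lem-mean-value}(ii) gives $\fint_{B_{\theta r}(y)}w\dm\leq C\theta^2r^2$. Averaging in $y$ and using doubling, we get $\fint_{B_{r/2}(x)}w\dm\leq C\theta^2r^2$ for $\theta<1/2$. Hence
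\begin{equation}\label{eq-decomposition}
u=P(\phi)+v+w,\qquad w\geq0,\qquad\fint_{B_r(x)}w\dm=o(r^2),
\end{equation}
where $v$ satisfies \eqref{eq-v}. The theorem follows.
\end{proof}

\section{A linear almost splitting estimate}\label{sec-linear}
The proof of Theorem~\ref{thm-linear} compares two opposite inequalities for $D=d_y^2-|\Psi|^2$. Since $D$ is almost superharmonic, its average on a large ball is controlled by its average on a small ball. On the other hand, the Bishop--Gromov monotonicity forces the average to decay quadratically with the radius.

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
We write $B_s=B_s(y)$ and normalize $\m(B_1)=1$. All constants depend only on $n$. Since $0\leq D\leq d_y^2$, we may assume that $\delta$ is small. Then $\m(B_8)\leq C$ and $\m(B_s)\geq cs^n$ for $s\leq1$.

Let $\rho=|\Psi|$, $H=(\langle\nabla\Psi_i,\nabla\Psi_j\rangle)$ and $h=n-\tr H+|\Delta\Psi|$, so that $\int_{B_8}h\dm\leq C\delta$. We have $0\leq H\leq I$, because $\Psi$ is $1$-Lipschitz. Since $\Delta\rho^2=2\tr H+2\Psi\cdot\Delta\Psi$ and $|\nabla\rho^2|^2=4H\Psi\cdot\Psi$, in $B_8$ we obtain
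\begin{equation}\label{eq-rho}
|\Delta\rho^2-2n|\leq16h,\qquad\big||\nabla\rho^2|^2-4\rho^2\big|\leq4\rho^2h.
\end{equation}
By (b), we also have
\begin{equation}\label{eq-distance}
\Delta d_y^2\leq2n+64\delta,\qquad|\nabla d_y^2|^2=4d_y^2.
\end{equation}

(\emph{Step 1}. From small balls to large balls.) Let $g=(16h+64\delta)\mathbf{1}_{B_8}$. Then $Rg\geq0$, $\int Rg\dm\leq C\delta$, and
\begin{equation*}
\Delta(D+Rg)\leq Rg\leq D+Rg\quad\text{in }B_8.
\end{equation*}
We apply Lemma~\ref{lem-mean-value}(ii) with $r=4$ and bound the infimum by the average over $B_\sigma$. For every $\sigma\in(0,1)$, this gives
\begin{equation}\label{eq-outward}
\int_{B_4}D\dm\leq C\fint_{B_\sigma}D\dm+C\sigma^{-n}\delta.
\end{equation}
As $D\leq\sigma^2$ in $B_\sigma$, the choice $\sigma=\delta^{1/(n+2)}$ shows that $\int_{B_4}D\dm\leq C\delta^{2/(n+2)}$. The function $D$ is nonnegative and $32$-Lipschitz, and so $D\leq1$ in $B_3$ if $\delta$ is small. In particular,
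\begin{equation}\label{eq-proper}
\rho^2\geq3\quad\text{in }B_3\setminus B_2.
\end{equation}

(\emph{Step 2}. From large balls to small balls.) Fix a smooth nonincreasing function $f$ on $[0,\infty)$ with $f'=-1$ on $[0,1]$ and $f=0$ on $[2,\infty)$. For $q\in\{\rho^2,d_y^2\}$ and $s\in(0,1]$, set
\begin{equation*}
I_q(s)\coloneqq s^{-n}\int_{B_3}f(q/s^2)\dm.
\end{equation*}
Then
\begin{equation*}
I_q'(s)=-\frac{1}{2s^{n+1}}\int_{B_3}\Big(2nf(q/s^2)+\frac{4q}{s^2}f'(q/s^2)\Big)\dm.
\end{equation*}
By \eqref{eq-proper}, the function $f(q/s^2)$ vanishes in $B_3\setminus B_2$, and so it is an admissible test function for $\Delta q$ in $B_3$. The result of this test is $-s^{-2}\int_{B_3}f'(q/s^2)|\nabla q|^2\dm$. Since $q/s^2\leq2$ wherever $f'(q/s^2)\neq0$, the estimates \eqref{eq-rho} and \eqref{eq-distance} imply
\begin{equation*}
|I_{\rho^2}'(s)|\leq Cs^{-n-1}\delta\quad\text{and}\quad I_{d_y^2}'(s)\leq Cs^{-n-1}\delta.
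\end{equation*}
Hence $J=I_{\rho^2}-I_{d_y^2}$ satisfies $J(\sigma)\leq J(1)+C\sigma^{-n}\delta$.

The integrand $f(\rho^2/s^2)-f(d_y^2/s^2)$ lies between $0$ and $CD/s^2$, and it equals $D/s^2$ in $B_s$. Therefore
\begin{equation}\label{eq-inward}
c\sigma^{-2}\fint_{B_\sigma}D\dm\leq J(\sigma)\leq C\int_{B_4}D\dm+C\sigma^{-n}\delta.
\end{equation}
Inserting \eqref{eq-inward} into \eqref{eq-outward}, we arrive at
\begin{equation*}
\int_{B_4}D\dm\leq C\sigma^2\int_{B_4}D\dm+C\sigma^{-n}\delta.
\end{equation*}
We conclude by choosing $\sigma=\sigma(n)$ with $C\sigma^2\leq1/2$.
\end{proof}

We apply the theorem to a quadratic correction of a harmonic chart. The idea of such a correction is taken from \cite{BMS23}. What we need in addition is the uniformity in $y$ in \eqref{eq-normal-distance}.

\begin{corollary}\label{cor-normal}
Let $X$ be non-collapsed, and let $\phi$ be a harmonic chart. For almost every $x\in U_\phi$, after an invertible affine change of $\phi$ with $\phi(x)=0$, there is a homogeneous quadratic map $Q:\R^n\to\R^n$ such that $\Phi=\phi+Q(\phi)$ and $H=(\langle\nabla\Phi_i,\nabla\Phi_j\rangle)$ satisfy
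\begin{equation}\label{eq-normal-metric}
\fint_{B_r(x)}|H-I|\dm=o(r)
\end{equation}
and
\begin{equation}\label{eq-normal-distance}
\sup_{y\in B_r(x)}\fint_{B_r(y)}\big|d_y^2-|\Phi-\Phi(y)|^2\big|\dm=o(r^3).
\end{equation}
\end{corollary}

\begin{proof}
Let $G=(\langle\nabla\phi_i,\nabla\phi_j\rangle)$, and write $\Hess\phi_k=\sum_{i,j}\Gamma^k_{ij}\,\dd\phi_i\otimes\dd\phi_j$ on $U_\phi$. We choose a Lebesgue point $x$ as in the proof of Lemma~\ref{lem-bounded}. This choice is not affected by affine changes of $\phi$, and so we may assume that $\phi(x)=0$ and $G(x)=I$. Set
\begin{equation*}
\Phi_k\coloneqq\phi_k-\frac12\sum_{i,j}\Gamma^k_{ij}(x)\phi_i\phi_j.
\end{equation*}
As in that proof, $\fint_{B_r(x)}|\Hess\Phi_k|^2\dm\to0$ and $\fint_{B_r(x)}|H-I|\dm\to0$. Now \eqref{eq-hessian-rule} and \eqref{eq-telescope} give \eqref{eq-normal-metric}, and (f) gives
\begin{equation}\label{eq-normal-laplacian}
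\fint_{B_r(x)}|\Delta\Phi|\dm=o(1).
\end{equation}

We next claim that $\Phi$ is $(1+o(r))$-Lipschitz in $B_r(x)$. The matrix $M_{ki}=\sum_j\Gamma^k_{ij}(x)\phi_j$ has harmonic entries, it is $O(r)$ in $B_r(x)$, and $H=(I-M)G(I-M)^T$. By \eqref{eq-normal-metric}, the matrix $E=G-I-M-M^T$ therefore satisfies $\fint_{B_r(x)}|E|\dm=o(r)$. For each unit vector $\xi$, Bochner's inequality gives
\begin{equation*}
\Delta(E\xi\cdot\xi)=\Delta|\nabla(\xi\cdot\phi)|^2\geq-C\quad\text{near }x.
\end{equation*}
By Lemma~\ref{lem-mean-value}(i), we have $E\leq o(r)I$ a.e. in $B_r(x)$, and hence $H\leq(1+o(r))I$ there. The claim follows by applying (a) to the functions $\xi\cdot\Phi$.

Let $L_r=1+o(r)$, with $L_r\geq1$, be a Lipschitz constant of $\Phi$ in $B_{9r}(x)$. For $y\in B_r(x)$, consider the map $\Psi=(\Phi-\Phi(y))/(rL_r)$ on the $\RCD(Kr^2,n)$ space $(X,d/r,\m)$. By \eqref{eq-normal-metric}, \eqref{eq-normal-laplacian} and doubling, it satisfies the assumptions of Theorem~\ref{thm-linear} with $\delta=o(r)$, uniformly in $y$. Scaling back, we obtain \eqref{eq-normal-distance}.
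\end{proof}

\section{Semiconcave functions}\label{sec-main}
In this section $X$ is non-collapsed, so that $\m=\mathcal{H}^n$. Suppose that $u$ is $\lambda$-concave in $B_{2r}(x_0)$, and let $y\in B_r(x_0)$. We apply Lemma~\ref{lem-first-variation} with $f=-d_y$ and $g=u$ to a geodesic from $z$ to $y$. Together with the concavity along this geodesic, it gives
\begin{equation}\label{eq-supergradient}
u(y)\leq u(z)-\tfrac12\langle\nabla d_y^2,\nabla u\rangle(z)+\tfrac\lambda2d_y^2(z)\quad\text{for a.e. }z\in B_r(x_0).
\end{equation}

To use Theorem~\ref{thm-mean}, we need an upper bound for $\Delta u$. This can fail at boundary points, as a linear function on a half-space shows. We derive it at manifold points from the gradient flow of $u$, as is customary in Alexandrov geometry; see \cite{Pet11}. For globally defined functions on $\RCD$ spaces, the flow was constructed by Sturm~\cite{Stu18} as a limit of diffusions. We give a local version of this construction.

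\begin{lemma}\label{lem-laplacian}
Let $u$ be $\lambda$-concave near $x_0$, where $\lambda\geq0$, and suppose that a neighborhood of $x_0$ is homeomorphic to an open subset of $\R^n$. Then $\Delta u\leq n\lambda$ near $x_0$.
\end{lemma}

\begin{proof}
We write $B_s=B_s(x_0)$, and choose $r\leq1$ such that $B_{6r}$ is compactly contained in both neighborhoods. After changing $u$ outside $B_{6r}$, we may assume that it is $L$-Lipschitz with compact support, where $L>0$. Let $T=r/(8L)$.

(\emph{Step 1}. Gradient curves.) We claim that for each $x\in B_{r/8}$ there is an $L$-Lipschitz curve $c:[0,T]\to B_{r/4}$ with $c_0=x$ such that
\begin{equation}\label{eq-evi}
\tfrac12d_y^2(c_t)-\tfrac12d_y^2(c_s)\leq\int_s^t\Big(u(c_\tau)-u(y)+\tfrac\lambda2d_y^2(c_\tau)\Big)\,\dd\tau
\end{equation}
for all $y\in B_{r/4}$ and $0\leq s\leq t\leq T$.

For small $\varepsilon>0$, let $\mu_t=\varrho_t\m$ solve
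\begin{equation*}
\partial_t\varrho=\varepsilon\Delta\varrho-\operatorname{div}(\varrho\nabla u),\qquad\varrho_0=\mathbf{1}_{B_\varepsilon(x)}/\m(B_\varepsilon(x)).
\end{equation*}
That is, $e^{-u/\varepsilon}\varrho_t$ is the heat flow on $(X,d,e^{u/\varepsilon}\m)$ at time $\varepsilon t$. Thus $\mu_t$ is a probability measure, and for $t>0$ the density $\varrho_t$ belongs to $W^{1,2}$ and is continuously differentiable in $t$ with values in $L^2$.

Fix a smooth, concave, nondecreasing function $\vartheta$ with $\vartheta(s)=s$ for $s\leq r^2/8$, which is constant for $s\geq r^2/2$. Set $k_y=\vartheta(d_y^2/2)$. By \eqref{eq-comparison} we have $\Delta k_y\leq C$, and hence
\begin{equation}\label{eq-moment}
\frac{\dd}{\dd t}\int k_y\,\dd\mu_t\leq\int\langle\nabla k_y,\nabla u\rangle\,\dd\mu_t+C\varepsilon\quad\text{for every }y\in X.
\end{equation}
Since $|\nabla k_y|^2\leq2k_y$, it follows that
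\begin{equation}\label{eq-speed}
\Big(2\int k_y\,\dd\mu_t\Big)^{1/2}\leq\Big(2\int k_y\,\dd\mu_s\Big)^{1/2}+L(t-s)+C\sqrt\varepsilon\quad\text{for }s\leq t\leq T.
\end{equation}
Taking $y=x$ and $s=0$, we see that $\mu_t(B_r)\geq1/2$ when $\varepsilon$ is small. For $y\in B_{2r}$, the inequality \eqref{eq-supergradient} and $s\vartheta'(s)\leq\vartheta(s)$ give
\begin{equation}\label{eq-drift}
\langle\nabla k_y,\nabla u\rangle(z)\leq\vartheta'\big(d(y,z)^2/2\big)\big(u(z)-u(y)\big)+\lambda k_y(z)\quad\text{for a.e. }z.
\end{equation}

Consider $V(t)=\iint k_y(z)\,\dd\mu_t(z)\,\dd\mu_t(y)$. Up to an additive constant, this is a bounded symmetric quadratic form of $\varrho_t\in L^2$, by (f) and the Schur test. We may therefore differentiate it using \eqref{eq-moment}. The first term on the right of \eqref{eq-drift} is bounded and antisymmetric in $(y,z)$, and so its integral against $\mu_t\otimes\mu_t$ vanishes. Hence
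\begin{equation*}
V'\leq2\lambda V+C\mu_t(X\setminus B_{2r})+C\varepsilon\leq CV+C\varepsilon,
\end{equation*}
where we used $V\geq(r^2/8)\mu_t(B_r)\mu_t(X\setminus B_{2r})$. Since $V(0)\leq2\varepsilon^2$, we obtain $V\leq C\varepsilon$ on $[0,T]$.

Thus there are points $c^\varepsilon_t$, with $c_0^\varepsilon=x$, such that $\int k_{c^\varepsilon_t}\,\dd\mu_t\leq C\varepsilon$. By \eqref{eq-speed} with $y=c_s^\varepsilon$, we have $d(c^\varepsilon_s,c^\varepsilon_t)\leq L|t-s|+o(1)$ uniformly as $\varepsilon\to0$. Along a subsequence, $c^\varepsilon$ converges uniformly to an $L$-Lipschitz curve $c$, and $\mu_t$ converges weakly to the Dirac mass at $c_t$. We integrate \eqref{eq-moment} in time, use \eqref{eq-drift}, and pass to the limit. Since $d(c_t,y)<r/2$ for $y\in B_{r/4}$, this proves \eqref{eq-evi}.

(\emph{Step 2}. Properties of the flow.) Let $c$ and $\tilde c$ be two such curves. Adding \eqref{eq-evi} for $c$ with $y=\tilde c_t$ and for $\tilde c$ with $y=c_s$, we get
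\begin{equation*}
\tfrac12d(c_t,\tilde c_t)^2-\tfrac12d(c_s,\tilde c_s)^2\leq\lambda(t-s)d(c_s,\tilde c_s)^2+C(t-s)^2.
\end{equation*}
Therefore $F_t(x)\coloneqq c_t$ defines an $e^{\lambda t}$-Lipschitz map on $B_{r/8}$.

Let $\ell$ be the ascending slope of $u$ at $x$, and let $\alpha=\limsup_{t\to0}d(c_t,x)/t$. From \eqref{eq-evi} with $y=x$ and $s=0$, we get $\alpha^2\leq\ell\alpha$, and so $\alpha\leq\ell$. By $\lambda$-concavity along geodesics from $x$, for all small $t$ there are points $y_t$ with $d(x,y_t)=\ell t$ and $u(y_t)-u(x)=\ell^2t+o(t)$. Then \eqref{eq-evi} gives
\begin{equation*}
\tfrac12d(c_t,y_t)^2\leq\tfrac12\ell^2t^2+\int_0^t\ell^2\tau\,\dd\tau-\ell^2t^2+o(t^2)=o(t^2).
\end{equation*}
Hence $u(c_t)-u(x)=\ell^2t+o(t)$. By (a) and Lemma~\ref{lem-first-variation}, every Lipschitz function $\zeta$ satisfies
\begin{equation}\label{eq-flow-derivative}
\frac{\zeta\circ F_t-\zeta}{t}\to\langle\nabla\zeta,\nabla u\rangle\quad\text{boundedly and a.e. in }B_{r/8}.
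\end{equation}

(\emph{Step 3}. Volume comparison.) Let $\zeta\geq0$ be Lipschitz with compact support $S\subset B_{r/8}$. The maps $F_t$ are continuous and converge uniformly to the identity. Brouwer's theorem, applied in a topological chart, shows that $S\subset F_t(B_{r/8})$ for small $t$. For $a>0$, the set $\{\zeta>a\}$ is then the image of $\{\zeta\circ F_t>a\}$ under an $e^{\lambda t}$-Lipschitz map. Since $\m=\mathcal{H}^n$, integration in $a$ gives
\begin{equation*}
\int_{B_{r/8}}\zeta\circ F_t\dm\geq e^{-n\lambda t}\int\zeta\dm.
\end{equation*}
By \eqref{eq-flow-derivative}, we conclude that $-\int\langle\nabla\zeta,\nabla u\rangle\dm\leq n\lambda\int\zeta\dm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By (f) and Lemma~\ref{lem-laplacian}, $\Delta u$ is locally bounded above in an open subset of $U$ of full measure. Hence, at almost every $x\in U_\phi$, both the decomposition \eqref{eq-decomposition} and Corollary~\ref{cor-normal} hold. We fix such a point, and normalize $\phi$ as in the corollary. In view of \eqref{eq-decomposition}, it remains to show that
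\begin{equation}\label{eq-goal}
\sup_{B_r(x)}\big(u-P(\phi)\big)\leq o(r^2).
\end{equation}

Fix $\theta\in(0,1)$, and let $s=\theta r$ and $y\in B_r(x)$. Below, $C$ is independent of $\theta$, $r$ and $y$. The terms $o(\cdot)$ may depend on $\theta$, but they are uniform in $y$. By doubling, the average of a nonnegative function over $B_s(y)$ is at most $C_\theta$ times its average over $B_r(y)$ or over $B_{2r}(x)$.

Let $\zeta$ be the multiple of $(s-d_y)^+$ with integral one, so that $\zeta+s|\nabla\zeta|\leq C/\m(B_s(y))$. For a Lipschitz function $f$, we define
\begin{equation*}
\mathcal{T}f\coloneqq\int\zeta\Big(f-\tfrac12\langle\nabla d_y^2,\nabla f\rangle\Big)\dm.
\end{equation*}
For small $r$, averaging \eqref{eq-supergradient} gives
\begin{equation}\label{eq-averaged}
u(y)\leq\mathcal{T}u+Cs^2.
\end{equation}
With $b=DP(0)$, we write
\begin{equation*}
u=l+q+v+w,\qquad l\coloneqq P(0)+b\cdot\Phi,\qquad q\coloneqq P(\phi)-l,
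\end{equation*}
and estimate the four terms separately.

\begin{enumerate}[(i)]
\item Let $D=d_y^2-|\Phi-\Phi(y)|^2$. We have
\begin{equation*}
\tfrac12\big\langle\nabla|\Phi-\Phi(y)|^2,\nabla l\big\rangle=Hb\cdot(\Phi-\Phi(y))=l-l(y)+(H-I)b\cdot(\Phi-\Phi(y)).
\end{equation*}
Integrating by parts in the term that contains $\nabla D$, we obtain
\begin{equation*}
\mathcal{T}l=l(y)-\int\zeta\,(H-I)b\cdot(\Phi-\Phi(y))\dm+\frac12\int D\big(\langle\nabla\zeta,\nabla l\rangle+\zeta\Delta l\big)\dm.
\end{equation*}
Both $\nabla l$ and $\Delta l$ are bounded near $x$. Thus \eqref{eq-normal-metric} and \eqref{eq-normal-distance} give
\begin{equation*}
|\mathcal{T}l-l(y)|\leq Cs\fint_{B_s(y)}|H-I|\dm+\frac Cs\fint_{B_s(y)}|D|\dm=o(r^2).
\end{equation*}

\item The function $q$ is a homogeneous quadratic polynomial in $\phi$, and so it is $Cr$-Lipschitz in $B_{2r}(x)$. Hence $\mathcal{T}q\leq q(y)+Crs$.

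\item By \eqref{eq-v}, we have $|\mathcal{T}v|\leq C\fint_{B_s(y)}(|v|+s|\nabla v|)\dm=o(r^2)$.

\item Since $w\geq0$, we may test \eqref{eq-comparison} with $\zeta w$. This gives
\begin{equation*}
-\int\zeta\langle\nabla d_y^2,\nabla w\rangle\dm\leq C\int\zeta w\dm+\int w\langle\nabla d_y^2,\nabla\zeta\rangle\dm\leq C\fint_{B_s(y)}w\dm,
\end{equation*}
and so $\mathcal{T}w\leq o(r^2)$ by \eqref{eq-decomposition}.
\end{enumerate}

Inserting these bounds into \eqref{eq-averaged}, we find that
\begin{equation*}
u(y)\leq P(\phi(y))+C\theta r^2+o(r^2)\quad\text{for every }y\in B_r(x).
\end{equation*}
Since $\theta$ is arbitrary, \eqref{eq-goal} follows.
\end{proof}

\section{A counterexample}\label{sec-counterexample}
\begin{proposition}\label{prop-counterexample}
For every $N>5$ there is a bounded continuous function $\omega$ on $\R^5$ with the following properties. Let $d$ be the length distance of the metric $e^{2\omega}|\dd x|^2$, and let $\m=e^{2\omega}\dd x$. Then $(\R^5,d,\m)$ is an $\RCD(0,N)$ space, and the identity is a harmonic chart. However, for almost every $x\in(0,1)^5$ and every $p\neq x$, there is no affine function $P$ such that
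\begin{equation*}
d_p(y)=P(y)+O(|y-x|^2)\quad\text{as }y\to x.
\end{equation*}
\end{proposition}

\begin{proof}
In this proof, all balls, derivatives and averages are Euclidean. The construction is a time change of $\R^5$; see \cite{HS22} for the general theory. The measure $\m$ equals $e^{-3\omega}$ times the Riemannian volume. For smooth $\omega$, the formulas for a conformal change give the Bakry--\'Emery tensor
\begin{equation*}
\Ric_N=-(\Delta\omega)|\dd x|^2-\kappa\,\dd\omega\otimes\dd\omega,\qquad\kappa\coloneqq\frac{3(N-2)}{N-5}.
\end{equation*}
It is nonnegative whenever $V=e^{\kappa\omega}$ is superharmonic.

The function $\psi(x)=(1+|x|^2)^{-3/2}$ is superharmonic in $\R^5$. With $r_j=2^{-j}$ and $\rho_j=r_j^{7/4}$, we define
\begin{equation*}
V\coloneqq1+\sum_{j\geq1}\ \sum_{z\in r_j\mathbb{Z}^5\cap[0,1]^5}\psi_{j,z},\qquad\psi_{j,z}(x)\coloneqq r_j^{1/8}\psi\Big(\frac{x-z}{\rho_j}\Big),\qquad\omega\coloneqq\frac{\log V}{\kappa}.
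\end{equation*}
The inner sum is at most $Cr_j^{1/8}(1+\rho_j^3r_j^{-5})\leq Cr_j^{1/8}$. Hence the series converges uniformly, and the limit space is $\RCD(0,N)$ by the stability of this condition. Its Dirichlet energy is $\int|Df|^2\,\dd x$, and so the coordinate functions are harmonic.

Since $V$ is superharmonic, it belongs to $W^{1,1}_{\mathrm{loc}}$. Thus, at almost every $x\in(0,1)^5$,
\begin{equation}\label{eq-V}
\fint_{B_r(x)}|V-V(x)|\,\dd y=O(r).
\end{equation}
We fix such a point. For large $j$, write $r=r_j$ and $\rho=\rho_j$, and choose $z\in r\mathbb{Z}^5\cap[0,1]^5$ with $|z-x|\leq3r$. The function $V-\psi_{j,z}$ is superharmonic, and the average of $\psi_{j,z}$ over any ball of radius $r$ is at most $C(\rho/r)^3\leq Cr$. The mean value inequality and \eqref{eq-V} give $V-\psi_{j,z}\geq V(x)-Cr$ in $B_\rho(z)$. Consequently,
\begin{equation*}
e^{\omega}\geq e^{\omega(x)}+cr^{1/8}\quad\text{in }B_\rho(z).
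\end{equation*}
For large $j$, the point $p$ lies outside this ball. A minimizing geodesic from $p$ to $z$ meets $\partial B_\rho(z)$ for the last time at some point $z'$, and then
\begin{equation*}
d_p(z)-d_p(z')\geq e^{\omega(x)}\rho+cr^{15/8}.
\end{equation*}
If $P$ were as in the statement, then $|DP|\leq e^{\omega(x)}$ by the continuity of $\omega$. This would give $d_p(z)-d_p(z')\leq e^{\omega(x)}\rho+Cr^2$, which is a contradiction for large $j$.
\end{proof}

\begin{remark}[The dimension bound in Theorem~\ref{thm-linear}]
Take instead $V(x)=1+\psi(x/\varepsilon)$, which gives a smooth $\RCD(0,N)$ space, and let $y=0$ and $\Psi(x)=x$. The map $\Psi$ is harmonic and $1$-Lipschitz, and $5-|\nabla\Psi|^2\leq C\varepsilon^3|x|^{-3}$. Hence the integral assumption of Theorem~\ref{thm-linear} holds with $\delta=C\varepsilon^3$. On the other hand, $d_y(x)\geq|x|+c\varepsilon$ for $|x|\geq\varepsilon$, and so the average of $d_y^2-|\Psi|^2$ over the unit ball is at least $c\delta^{1/3}$. Thus the linear rate fails for $n=5$ and every $N>5$.
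\end{remark}

\end{document}
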